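\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[totalwidth=160mm,totalheight=247mm]{geometry}
\usepackage{enumitem}
\setlist{noitemsep}
\setlist[enumerate]{label=(\arabic*)}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareTextFontCommand{\tdef}{\itshape\bfseries}

\title{\textbf{Linearly recurrent codings of toral translations\\ and the Brjuno condition}}
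\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-12mm}
\begin{abstract}
We prove that every Diophantine translation of the torus $\T^d$, in every dimension,
has a linearly recurrent natural coding on $d+1$ letters.
Apart from one initial substitution, these codings are generated by infinite products
over a single finite family of substitutions with positive matrices, which depends only on $d$.

An arithmetic hypothesis is unavoidable. We show that a minimal translation is a topological factor
of some linearly recurrent subshift if and only if it satisfies the Brjuno condition,
and we find the exact condition for measurable factors as well.
This determines which numbers are eigenvalues of linearly recurrent subshifts.
\end{abstract}
{\small\tableofcontents}

\section{Introduction}

Rauzy's study of the Tribonacci substitution~\cite{Rau82} showed that a translation of $\T^2$
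can be coded by a highly ordered word, provided that fractal pieces are allowed.
It started a program: find, for the translations of $\T^d$, codings which play the part
that Sturmian words play on the circle.

One approach is to multiply substitutions taken from a fixed family.
Berth\'e, Bourdon, Jolivet and Siegel~\cite{BBJS} carried this out for the finite products
of three-letter Brun and Jacobi-Perron substitutions. They proved pure discrete spectrum for all admissible products,
and deduced that cubic fields contain translation vectors with substitutive natural codings.
Infinite products driven by continued fraction algorithms code almost every translation of $\T^2$~\cite{BST19},
even with complexity $2n+1$~\cite{BST23,PFN}, and almost every translation of $\T^3$~\cite{BST23}.
This method needs a negative second Lyapunov exponent, which the classical algorithms
appear to lose in high dimension~\cite{BST21}.
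Codings by polytopes exist for all minimal translations~\cite{BCCSY},
but their complexity is at least of order $n^d$~\cite{Che09}.

In passing from finite to infinite products, these constructions give up a basic property of substitutive words:
\emph{linear recurrence}, the occurrence of every factor of length $n$ in every window of length $Kn$.
This property is usually seen as the combinatorial form of bounded partial quotients.
A Sturmian word has it exactly when its slope is badly approximable~\cite{MH40,Dur00},
and bad approximability is also needed for cut and project sets with cubical windows~\cite{HKW18}.
One might therefore expect linearly recurrent codings to exist only for a null set of translations.
We show that they exist for almost all translations, already on the circle,
and that the true obstruction is the one known from small divisor problems.

Our question is closely tied to the spectral theory of linearly recurrent systems.
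Cortez, Durand, Host and Maass~\cite{CDHM03} and Bressaud, Durand and Maass~\cite{BDM05}
gave criteria for a number to be an eigenvalue of a \emph{given} system; see~\cite{BCE26} for recent extensions.
We determine which numbers occur when the system is allowed to vary.

\paragraph{Combinatorial methods}
We use no continued fraction algorithm. A letter is regarded as a vector of the lattice $\Z^{d+1}$
close to the line of direction $(1,\alpha)$, and we use two ingredients.

The first is a way of performing an arbitrary change of lattice basis, with matrix of norm $2^J$,
by about $J$ positive substitutions of bounded size. A few extra letters serve as registers for Horner's scheme.
The letters stay close to the line throughout, and the errors add up to the Brjuno sum.
The link between this sum and bases of simultaneous approximations was used in KAM theory by Bounemoura and Fischler~\cite{BF13}.

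The second ingredient forces pure discrete spectrum. Between two changes of basis we insert a long power
of one fixed Pisot substitution on $d+2$ letters. Its Rauzy fractal contains the origin in its interior,
which is the property studied in~\cite{BBJS} and which goes back here to~\cite{FS92,Aki99}.
This produces coincidences, in the sense of~\cite{Sol97,IR06}, among all the codings of a point.
The extra letter would normally create an extra eigenvalue. We prevent this by moving the extra frequency
to a nearby element of $\Z+\Z\alpha_1+\dots+\Z\alpha_d$, in the spirit of~\cite{AK70}.

\paragraph{Main results}
Let $1,\alpha_1,\dots,\alpha_d$ be rationally independent, let $\|\cdot\|_\Z$ denote the distance to the nearest integer, and put
\[
\Omega(Q)=\min_{k\in\Z^d,\ 0<|k|\leq Q}\|k\cdot\alpha\|_\Z,
\qquad
\B_p(\alpha)=\sum_{m\geq0}2^{-pm}\log\frac1{\Omega(2^m)} .
\]
The \tdef{Brjuno condition} is $\B_1(\alpha)<\infty$.
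We call $\alpha$ \tdef{quasi-Diophantine} if there is $\gamma$ such that
$\log(1/\Omega(Q))\leq(\log Q)^\gamma$ for all large $Q$.
Every Diophantine vector has this property. Our results are stated in Section~\ref{sect:main}.
\begin{itemize}
\item In \textbf{Theorem~\ref{theo:factor}} we prove that the translation by $\alpha$ is a topological factor
of a linearly recurrent subshift if and only if $\B_1(\alpha)<\infty$,
and a measurable factor of one if and only if $\B_2(\alpha)<\infty$.
\item In \textbf{Theorem~\ref{theo:coding}} we prove that every quasi-Diophantine translation of $\T^d$
has a linearly recurrent natural coding on $d+1$ letters.
After the first one, all the substitutions used belong to a finite set depending only on $d$.
\end{itemize}
These theorems have dynamical and number-theoretical consequences.
\begin{itemize}
\item In \textbf{Corollary~\ref{coro:brs}} we show that all the cylinders of these codings are bounded remainder sets.
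\item In \textbf{Corollary~\ref{coro:eigen}} we describe the eigenvalues of linearly recurrent subshifts by continued fractions.
\item In \textbf{Corollary~\ref{coro:typical}} we deduce that almost every translation, and every minimal algebraic one,
has a linearly recurrent natural coding, whereas a Baire generic one has none.
\end{itemize}
The conditions in Theorem~\ref{theo:factor} are exact. For natural codings a gap remains
between the necessary Brjuno condition and our sufficient condition; see Remark~\ref{rema:gap}.

\paragraph{Organization of the paper}
Section~\ref{sect:prelim} gathers definitions and the known results that we need.
Section~\ref{sect:gen} develops the general tools: ladders of substitutions and changes of basis.
In Section~\ref{sect:tech} we build the two ladders on which the theorems rest, and we prove the coincidence property.
The main results are derived in Section~\ref{sect:main}.

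\section{Preliminaries}
\label{sect:prelim}

We fix $d\geq1$ and a vector $\alpha\in\R^d$ such that $1,\alpha_1,\dots,\alpha_d$ are rationally independent, and we put $D=d+2$.
Vectors are measured with the supremum norm $|\cdot|$, and linear maps with the corresponding operator norm $\|\cdot\|$.
The letters $C$ and $c_0$ denote positive constants depending only on $d$, while $C_\alpha$ may also depend on $\alpha$.
Their values may change from line to line.

\subsection{Substitutions and linear recurrence}

All alphabets are finite and have at least two letters.
A \tdef{substitution} $\tau:\A'\to\A^\star$ is a non-erasing morphism of free monoids.
It is \tdef{full} if every word $\tau(b)$ contains every letter of $\A$, and all these words begin with the same letter.
The \tdef{abelianization} of a word over $\A$ is the vector of $\Z^\A$ which counts its letters.
The canonical basis of $\Z^\A$ is written $(\bb_a)_{a\in\A}$.

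Let $S$ be the shift. A subshift is \tdef{linearly recurrent} if there is $K$ such that, for every $n$,
each of its factors of length $Kn$ contains each of its factors of length $n$.
Such a subshift is minimal and uniquely ergodic, and has at most linear factor complexity~\cite{Dur00}.
We use the following criteria, in which the integers $H_a(j)$ are the heights of a nested sequence of Kakutani-Rokhlin partitions.

\begin{prop}[\cite{CDHM03}, {\cite[Theorem 1]{BDM05}}]
\label{prop:BDM}
Let $X$ be an infinite linearly recurrent subshift. There are vectors $H(j)=(H_a(j))_a$ of positive integers,
with $\min_aH_a(j)\to\infty$ and $H(j+1)=M(j)H(j)$ for matrices $M(j)$ in a finite set of integer matrices,
with the following property. For $\theta\in\R$, the series
$\sum_j\max_a\|\theta H_a(j)\|_\Z^p$ converges for $p=1$ if and only if $\exp(2\pi i\theta)$ is a continuous eigenvalue of $X$,
and it converges for $p=2$ if and only if $\exp(2\pi i\theta)$ is an eigenvalue for the invariant measure.
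\end{prop}

\subsection{Toral translations and natural codings}

Let $R_\alpha$ be the translation by $\alpha$ on $\T^d=\R^d/\Z^d$.
The unit cube is a union of $d!$ unimodular lattice simplices, and $\alpha$ lies on no rational affine hyperplane.
We can therefore fix a unimodular simplex, with vertices $p_0,\dots,p_d\in\Z^d$, which contains $\alpha$ in its interior.
Put $\A_0=\{0,\dots,d\}$.

\begin{defi}
\label{defi:natural}
A minimal subshift $X\subseteq\A_0^\Z$ is a \tdef{natural coding} of $R_\alpha$
if there is a continuous map $\varphi:X\to\R^d$ such that
\begin{equation}
\label{eq:cocycle}
\varphi(Sx)=\varphi(x)+\alpha-p_{x_0}\qquad(x\in X),
\end{equation}
and such that:
\begin{enumerate}
\item almost every point of $\T^d$ has exactly one preimage under $\pi=\varphi\bmod\Z^d$;
\item each set $F_a=\varphi(\{x:x_0=a\})$ is the closure of its interior and has a boundary of measure zero;
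\item the sets $F_a+p$, with $a\in\A_0$ and $p\in\Z^d$, cover $\R^d$ and are disjoint in measure.
\end{enumerate}
\end{defi}

Thus $\bigcup_aF_a$ is a fundamental domain on which $R_\alpha$ acts as an exchange of $d+1$ pieces.
The subshift $X$ codes this exchange and is measure-theoretically conjugate to it.

\subsection{The lattice of approximations}

We work in the unimodular lattice
\[
\Lambda=\{(t,\,t\alpha-p):t\in\Z,\ p\in\Z^d\}\subseteq\R\times\R^d .
\]
For $w\in\R\times\R^d$ we write $w=(h(w),e(w))$, and we call $h(w)$ the \tdef{height} and $e(w)$ the \tdef{error} of $w$.
The vectors without error form the line $\R\bu$, where $\bu=(1,0)$.
The dual lattice $\Lambda^*$ consists of the linear forms
\[
\chi=(\xi,k):w\mapsto \xi\, h(w)+k\cdot e(w),\qquad k\in\Z^d,\quad \xi\in\Z-k\cdot\alpha .
\]
By rational independence, $\xi\neq0$ whenever $\chi\neq0$.

If $G$ is a basis of a lattice and $P$ is a point of the ambient space, we write $|P|_G$
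for the largest absolute value of a coordinate of $P$ in $G$.
We write $[P]_G$ for a lattice point with $|P-[P]_G|_G\leq1/2$.

\begin{lemm}
\label{lemm:basis}
For every $Q\geq1$, the lattice $\Lambda$ has a basis $G$ whose vectors satisfy
$|e(g)|\leq C/Q$ and $|g|\leq C/\Omega(Q)$. Moreover $|w|_G\leq C\,\Omega(Q)^{-d}|w|$ for all $w$.
\end{lemm}

\begin{proof}
Every non-zero $(\xi,k)\in\Lambda^*$ satisfies $\max(|\xi|/\Omega(Q),|k|/Q)\geq1$.
By Mahler's transference theorem~\cite[Chapters V and VIII]{Cas59}, $\Lambda$ has a basis
whose vectors have length at most $C$ for the dual norm, which is at least $\Omega(Q)|h|+Q|e|$.
The last claim follows from Cramer's rule, as $\Lambda$ is unimodular.
\end{proof}

\subsection{The multibonacci substitution}
\label{subsec:sigma}

Let $\sigma$ be the substitution on $\{1,\dots,D\}$ given by $\sigma(a)=1(a+1)$ for $a<D$, and $\sigma(D)=1$.
The power $\sigma^D$ is full. For $s\geq D$, each word $\sigma^s(a)$ is a prefix of the fixed point $\sigma^\infty(1)$.

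The incidence matrix $M$ of $\sigma$ is unimodular. Its dominant eigenvalue $\beta$ is a Pisot number of degree $D$,
with $\beta^D=\beta^{D-1}+\dots+1$.
Let $f$ be the positive eigenvector with $\sum_af_a=1$, and let $\ell$ be the linear form with $\ell\circ M=\beta\ell$ and $\ell(\bb_1)=1$.
There is $\vartheta<1$ such that
\begin{equation}
\label{eq:pisot}
\Big|M^sz-\beta^s\frac{\ell(z)}{\ell(f)}f\Big|\leq C\vartheta^s|z|\qquad(z\in\R^D,\ s\geq0).
\end{equation}

The form $\ell$ maps $\Z^D$ bijectively onto $\Z[\beta]$.
It maps the abelianizations of the prefixes of $\sigma^\infty(1)$ onto the \tdef{$\beta$-integers},
the non-negative numbers whose greedy expansion in base $\beta$ has no fractional part~\cite{DT89}.
By a theorem of Frougny and Solomyak~\cite{FS92}, every non-negative element of $\Z[\beta]$ has a finite greedy expansion.
We need this in the following geometric form, due to Akiyama~\cite{Aki99}.

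\begin{lemm}
\label{lemm:inner}
There is $\kappa>0$ such that every $q\in\Z^D$ with $\dist(q,\R f)\leq\kappa$ and $\ell(q)\geq0$
is the abelianization of a prefix of $\sigma^\infty(1)$.
\end{lemm}

\begin{proof}
For $y\in\Z[\beta]$ let $|y|'$ be the largest modulus of its images under the other $D-1$ embeddings of $\Q(\beta)$.
Then $|\ell(q)|'$ is comparable to $\dist(q,\R f)$, and $|\cdot|'$ is bounded on the $\beta$-integers.
Hence the fractional parts in base $\beta$ of the numbers $y\geq0$ with $|y|'\leq1$ form a finite subset of $\Z[\beta]$.
Their expansions have at most $L$ digits, for some $L$, so $\beta^Ly$ is a $\beta$-integer for all these $y$.
If $\kappa$ is small enough, this applies to $y=\beta^{-L}\ell(q)$.
\end{proof}

\section{Generating discrete lines with substitutions}
\label{sect:gen}

\subsection{Outline of the strategy}

We give the letter $a\in\A_0$ the vector $(1,\alpha-p_a)$. These $d+1$ vectors form a basis of $\Lambda$,
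in which $\bu$ has positive coordinates. A word then becomes a broken line in $\Lambda$.

We build longer and longer words, level after level, by full substitutions of bounded size.
This alone gives linear recurrence.
If the errors of the words of successive levels are summable, then $R_\alpha$ is a factor (Section~\ref{subsec:ladders}).
To make the errors decrease we must pass from one basis of Lemma~\ref{lemm:basis} to the next.
The matrices involved are unbounded, and we spread each of them over many levels (Section~\ref{subsec:frames}).

These tools suffice for Theorem~\ref{theo:factor}.
For Theorem~\ref{theo:coding} we must also control the fibres of the factor map.
During a change of basis spread over $J$ levels, two broken lines over the same point can drift apart by a distance of order $J$.
By~\eqref{eq:pisot}, a block $\sigma^s$ placed just below these levels brings them together again when $J\vartheta^s$ is small.
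The arithmetic hypothesis serves to keep $J$ polynomial in $s$.

\subsection{Ladders and their subshifts}
\label{subsec:ladders}

Let $\mathcal S_d$ be the set of full substitutions whose alphabets have at most $K_d$ letters
and whose images have length at most $K_d$, taken up to renaming the letters.
This set is finite. The constant $K_d$ depends only on $d$, and is chosen large enough for the constructions below.

A \tdef{ladder} is a sequence of full substitutions $\tau_j:\A_{j+1}\to\A_j^\star$, $j\geq0$,
with $\tau_j\in\mathcal S_d$ for $j\geq1$.
A letter $a\in\A_j$ is said to be of \tdef{level} $j$.
Its \tdef{vector} $w_j(a)\in\Lambda$ is the sum of the vectors of the letters of $\tau_0\cdots\tau_{j-1}(a)$,
so that its height is the length of this word. We put
\[
\eps_j=\max_{a\in\A_j}|e(w_j(a))| .
\]
By fullness the heights tend to infinity. Moreover, for $j\geq2$,
\begin{equation}
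\label{eq:comparable}
\text{the ratio of any two heights of levels $j$ or $j+1$ is at most $C$.}
\end{equation}

The \tdef{subshift of the ladder} is the set $X$ of the $x\in\A_0^\Z$ whose factors all occur in words $\tau_0\cdots\tau_{j-1}(a)$.
A \tdef{hierarchy} of $x$ consists of partitions of $\Z$ into intervals, one partition for each level $j\geq0$.
The intervals, called \tdef{tiles} of level $j$, are labelled by letters of $\A_j$.
The labels of level $0$ spell $x$, and a tile of level $j+1$ with label $b$
is a union of consecutive tiles of level $j$ whose labels spell $\tau_j(b)$.
By a diagonal argument, every $x\in X$ has a hierarchy. We do not need uniqueness.

\begin{prop}
\label{prop:ladder}
Let $X$ be the subshift of a ladder.
\begin{enumerate}
\item $X$ is linearly recurrent.
\item If $\sum_j\eps_j<\infty$, there is a continuous solution $\varphi$ of~\eqref{eq:cocycle}, so $R_\alpha$ is a topological factor of $X$.
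Moreover $\varphi$ can be chosen so that every $x\in X$ has a hierarchy for which
\begin{equation}
\label{eq:tail}
|\varphi(S^tx)|\leq C\sum_{k\geq j}\eps_k\quad\text{whenever a tile of level $j\geq1$ starts at $t$.}
\end{equation}
\item If $\sum_j\eps_j^2<\infty$, then $R_\alpha$ is a measurable factor of $X$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $U$ be a factor, and let $j\geq2$ be the least level whose heights are all at least $|U|$.
Then $U$ occurs in the image of a word $aa'$ of level $j$ which occurs in some $\tau_j(bb')$.
Since all images under $\tau_j$ begin with the same letter, we may choose $b$ so that $aa'$ occurs in $\tau_j(bb'')$ for every letter $b''$.
Every tile of level $j+2$ contains a tile of level $j+1$ labelled $b$.
Hence $U$ occurs in any two consecutive tiles of level $j+2$.
By~\eqref{eq:comparable}, their length is at most a constant times $|U|$.

(2) Let $Y$ be the compact space of pairs formed by a point of $X$ and one of its hierarchies, with the shift action.
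For $y\in Y$, let $Z_j(y)$ be the sum of the errors of the tiles of level $j$ which lie
in the tile of level $j+1$ containing $0$ and precede the tile of level $j$ containing $0$.
Then $|Z_j|\leq C\eps_j$ for $j\geq1$.
The sum $\psi_k=Z_0+\dots+Z_{k-1}$ is the error of the word read from the start of the tile of level $k$ containing $0$ up to position $-1$.
Thus $\psi_k(Sy)-\psi_k(y)$ equals $\alpha-p_{x_0}$, up to a term of norm at most $\eps_k$.
The uniform limit $\psi$ of the $\psi_k$ is therefore a continuous solution of~\eqref{eq:cocycle} on $Y$, and it satisfies~\eqref{eq:tail}.

In particular $x\mapsto\alpha-p_{x_0}$ has bounded Birkhoff sums on the minimal system $X$.
The Gottschalk-Hedlund theorem gives a continuous solution $\varphi$ on $X$.
On a minimal subset of $Y$, the difference $\psi-\varphi$ is invariant, hence constant, and we may take this constant to be $0$.
That subset projects onto $X$, which gives~\eqref{eq:tail}.
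The map $\pi=\varphi\bmod\Z^d$ is onto because $R_\alpha$ is minimal.

(3) Take an invariant probability measure on $Y$. It projects to the invariant measure of $X$.
Given the label of the tile of level $k$ containing $0$, the position of $0$ in that tile is uniform.
So the labels $a_k,a_{k-1},\dots$ of the tiles containing $0$ form a Markov chain,
in which each step selects a subtile with probability proportional to its length.
The variable $Z_j$ is determined by the step from level $j+1$ to level $j$.

By fullness and~\eqref{eq:comparable}, all transition probabilities between levels $\geq2$ are at least $c_0$.
Doeblin's estimate gives, for each coordinate,
\[
|\operatorname{Cov}(Z_j,Z_k)|\leq C(1-c_0)^{|j-k|}\eps_j\eps_k\qquad(j,k\geq2).
\]
Hence the variances of the $\psi_k$ are bounded.
For fixed $t$, the Birkhoff sum of length $t$ of $\alpha-p_{x_0}$ equals $\psi_k\circ S^t-\psi_k$
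outside a set whose measure tends to $0$ as $k\to\infty$.
These Birkhoff sums are therefore bounded in $L^2(X)$, uniformly in $t$.
It follows that~\eqref{eq:cocycle} has a solution in $L^2(X)$, and its reduction modulo $\Z^d$ is a measurable factor map.
\end{proof}

\subsection{Frames and changes of basis}
\label{subsec:frames}

Put $r=2D+1$ and $\A_{\mathrm{fr}}=\{-4,\dots,4\}^r$, and let $N=2\cdot9^r$.
A \tdef{frame} in a lattice $L$ is a tuple $(c;g_1,\dots,g_r)$ of elements of $L$.
We call $c$ the \tdef{carrier} and the $g_i$ the \tdef{registers}. Registers that are not written are zero.
A frame gives the letter $a\in\A_{\mathrm{fr}}$ the vector $c+\sum_ia_ig_i$.

A frame $(c';g'_1,\dots,g'_r)$ \tdef{follows} $(c;g_1,\dots,g_r)$ if
\[
c'=Nc+\sum_im_ig_i,\qquad g'_k=\sum_im_{ik}g_i,
\]
for some integers with $|m_i|\leq N$ and $|m_{ik}|\leq2$.

\begin{lemm}
\label{lemm:step}
If a frame follows another, there is a full substitution $\tau$ on $\A_{\mathrm{fr}}$, of constant length $N$,
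such that the new vector of each letter $a$ is the sum of the old vectors of the letters of $\tau(a)$.
\end{lemm}

\begin{proof}
The new vector of $a$ is $Nc+\sum_in_ig_i$, with $|n_i|\leq N+8r\leq2N$.
Write each letter of $\A_{\mathrm{fr}}$ once, starting with the zero letter. These $N/2$ letters sum to $0$ in $\Z^r$.
Then append $N/2$ letters whose sum is $(n_i)_i$, which is possible since $|n_i|\leq4\cdot N/2$.
\end{proof}

\begin{prop}
\label{prop:horner}
Let $G$ be a basis of a lattice $L$ of rank at most $D$, and let $P\in L\otimes\R$.
Let $y_0,\dots,y_k\in L$ with $k\leq D$, and let $J\geq1$ be an integer with $|y_i|_G<2^J$ for all $i$.
There is a sequence of $J+2$ frames, each following the previous one, which goes from
\[
([P]_G;\,G)\qquad\text{to}\qquad\big([N^{J+1}P]_G+y_0;\ y_1,\dots,y_k\big),
\]
and has the following property. If a seminorm vanishes at $P$ and is at most $\rho$ on $G$ and on the $y_i$,
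then it is at most $C\rho$ on the vectors of all the letters of all these frames.
\end{prop}

\begin{proof}
For $0\leq j\leq J$, let $y_i^{(j)}$ be obtained from $2^{j-J}y_i$ by rounding each coordinate in $G$ toward zero.
Then $y_i^{(0)}=0$, $y_i^{(J)}=y_i$ and $|y_i^{(j+1)}-2y_i^{(j)}|_G\leq1$.
Put $c_j=[N^jP]_G$, so that $|c_{j+1}-Nc_j|_G\leq(N+1)/2$.
The frames
\[
\big(c_j;\ G,\ y_0^{(j)},\dots,y_k^{(j)}\big),\qquad0\leq j\leq J,
\]
use at most $r$ registers, and each follows the previous one.
The frame $(c_{J+1}+y_0;y_1,\dots,y_k)$ follows the last of them.
In all these frames, the vector of a letter is the sum of a multiple of $P$
and of a combination of $G$ and the $y_i$ with real coefficients bounded by $C$.
\end{proof}

\section{Technical proofs}
\label{sect:tech}

\subsection{A ladder adapted to the Brjuno sums}

\begin{prop}
\label{prop:brjuno}
There is a ladder such that, for $p\in\{1,2\}$, the condition $\B_p(\alpha)<\infty$ implies $\sum_j\eps_j^p<\infty$.
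\end{prop}

\begin{proof}
Let $G_m$ be the basis of Lemma~\ref{lemm:basis} for $Q=2^m$.
Take $P_0=t\bu$ with $t$ large. The vectors of the letters of the frame $([P_0]_{G_0};G_0)$ are then within bounded distance of $t\bu$.
They have positive coordinates in the basis formed by the vectors of $\A_0$.
We can therefore choose a full substitution $\tau_0$ which gives level $1$ the vectors of this frame.

Suppose that we have reached a frame $([P_m]_{G_m};G_m)$ with $P_m\in\R\bu$.
We apply Proposition~\ref{prop:horner} with $G=G_m$, with $(y_1,\dots,y_{d+1})=G_{m+1}$, and with
\[
y_0=[P_{m+1}]_{G_{m+1}}-[P_{m+1}]_{G_m},\qquad P_{m+1}=N^{J+1}P_m .
\]
Whatever the value of $J$, Lemma~\ref{lemm:basis} gives
$|y_i|_{G_m}\leq C\,\Omega(2^{m+1})^{-d-1}$ and $|e(y_i)|\leq C2^{-m}$.
So we may take $J\leq C\log(1/\Omega(2^{m+1}))$.
By Lemma~\ref{lemm:step}, we reach the frame $([P_{m+1}]_{G_{m+1}};G_{m+1})$ after $J+1$ further levels.
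Using the seminorm $|e(\cdot)|$, we see that $\eps_j\leq C2^{-m}$ on these levels. Therefore
\[
\sum_{j\geq2}\eps_j^p\leq C\sum_{m\geq0}2^{-pm}\log\frac1{\Omega(2^{m+1})}\leq C\,\B_p(\alpha).\qedhere
\]
\end{proof}

\subsection{Inserting a power of the multibonacci substitution}

For the rest of Section~\ref{sect:tech}, we assume that $\alpha$ is quasi-Diophantine.

Consider a level $m$ of a ladder under construction, and let $W:\Z^{\A_m}\to\Lambda$ send $\bb_a$ to $w_m(a)$.
The \tdef{lift} of a letter of a level $j\geq m$ is the abelianization of its image under $\tau_m\cdots\tau_{j-1}$.
The map $W$ sends the lift of a letter to its vector.

\begin{defi}
A \tdef{chart} at level $m$ is a pair $(W,\iota)$, where $\iota:\Lambda\to\Z^{\A_m}$ is a homomorphism with $W\iota=\mathrm{id}$
whose linear extension sends $\bu$ to a vector $v$ with positive coordinates.
It is \tdef{balanced} if $\A_m=\{1,\dots,D\}$ and $\max_av_a/\min_av_a\leq3\max_af_a/\min_af_a$.
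\end{defi}

Level $0$ carries the chart $(W,W^{-1})$. In any chart we have $Wv=\bu$, and hence
\begin{equation}
\label{eq:chart}
|e(Wz)|\leq C\eps_m\dist(z,\R v),\qquad\dist(\iota(w),\R v)\leq\|\iota\|\,|e(w)| .
\end{equation}

\begin{prop}
\label{prop:stage}
Let $(W,\iota)$ be a chart at level $m$, which is balanced unless $m=0$.
Let $s$ be a positive multiple of $D$ with $\|W\|,\|\iota\|\leq\exp(s)$.
The ladder can be continued to a level $n$, and then to the level $m'=n+s/D$, in such a way that:
\begin{enumerate}
\item the lifts of the letters of levels $m,\dots,n$ are within distance $C$ of $\R v$,
and the lift of each $a\in\A_n$ is $\iota(w_n(a))$;
\item $\tau_j=\sigma^D$ for $n\leq j<m'$, and $\eps_j\leq C\exp(-2s)$ for $n\leq j\leq m'$;
\item level $m'$ carries a balanced chart $(W',\iota')$;
\item $n-m$, $\log\|W'\|$ and $\log\|\iota'\|$ are at most $s^{C_\alpha}$.
\end{enumerate}
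\end{prop}

\begin{proof}
Call a quantity \emph{moderate} if it is at most $\exp(s^{C_\alpha})$.
Since $\alpha$ is quasi-Diophantine, $1/\Omega(Q)$ is moderate whenever $Q$ is.
We use this fact a bounded number of times. Put $\rho=\exp(-2s)$.

\smallskip\noindent\emph{Step 1: two bases.}
By Lemma~\ref{lemm:basis}, there is a basis $G=(g_1,\dots,g_{d+1})$ of $\Lambda$ with moderate norms and with $|e(g_a)|\leq\rho$.
Put $g_D=0$. The map
\[
\Theta:\Z^D\to\Z\times\Lambda,\qquad z\mapsto\Big(\sum_az_a,\ \sum_az_ag_a\Big)
\]
is an isomorphism, and $T=\max(1,\|\Theta^{-1}\|)$ is moderate. Let
\[
\delta=\tfrac12\,\beta^{-s}\,\|M^{-s}\|^{-1}\min_af_a .
\]
Then $\delta\leq\beta^{-s}$, and $1/\delta$ is moderate.
Applying Lemma~\ref{lemm:basis} again, choose a basis $G'=(g'_1,\dots,g'_{d+1})$ with moderate norms and with
$|e(g'_a)|\leq\min(\rho,\delta/(DT))$.
Put $\Gamma=D(\max_a|g_a|+\max_a|g'_a|)$, and let $J$ be the least integer with $2^J>\exp(s)\Gamma+1$. Then $J\leq s^{C_\alpha}$.

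\smallskip\noindent\emph{Step 2: the carrier.}
Let $P_0$ be the multiple of $v$ whose smallest coordinate is $6$.
The point $P_1=N^{J+1}W(P_0)$ lies on $\R\bu$. Its height is moderate and at least $N^{J+1}$. Define
\[
c=\Big[P_1-\sum_af_ag_a\Big]_{G'},\qquad\zeta=c+\sum_af_ag_a-P_1,\qquad P=P_1+h(\zeta)\bu .
\]
Since $|\zeta|_{G'}\leq1/2$, we have $|c-P_1|\leq\Gamma$ and $|e(c)|\leq C\rho$.
The point $P$ lies on $\R\bu$, its height is moderate and at least $1$, and
\begin{equation}
\label{eq:carrier}
\Big|c+\sum_af_ag_a-P\Big|=|e(\zeta)|\leq\frac\delta{2T}.
\end{equation}

\smallskip\noindent\emph{Step 3: levels $m+1$ to $n$.}
We work in the lattice $\Z^{\A_m}$ with its canonical basis $E$.
The letters of the frame $([P_0]_E;E)$ have vectors with positive coordinates.
So there is a full substitution $\tau_m$ for which these vectors are the lifts of the letters of level $m+1$.
If $m>0$ the chart is balanced, so these vectors are bounded by $C$ and $\tau_m\in\mathcal S_d$.

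We apply Proposition~\ref{prop:horner} to $P_0$ and to
\[
y_a=\iota(g_a)\quad(1\leq a\leq d+1),\qquad y_0=\iota(c)-[N^{J+1}P_0]_E .
\]
As $\iota(P_1)=N^{J+1}P_0$, the choice of $J$ gives $|y_i|<2^J$ for all $i$.
By~\eqref{eq:chart}, all the $y_i$ are within distance $C$ of $\R v$.
Lemma~\ref{lemm:step} now continues the ladder to the level $n=m+J+2$,
where the lifts are given by the frame $(\iota(c);\iota(g_1),\dots,\iota(g_{d+1}))$.

At level $n$ we keep only the first $d+1$ unit vectors of $\A_{\mathrm{fr}}$ and the zero letter, and we rename them $1,\dots,D$.
The substitution $\tau_{n-1}$ remains full. The letter $a$ has lift $\iota(c+g_a)$ and vector $c+g_a$.
Using the seminorm $\dist(\cdot,\R v)$ in Proposition~\ref{prop:horner}, we obtain (1).
We also have $\eps_n\leq C\rho$.

\smallskip\noindent\emph{Step 4: a section at level $n$.}
Let $B:\Z^D\to\Lambda$ send $\bb_a$ to $c+g_a$. Thus $B\Theta^{-1}(t,w)=tc+w$. Put
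\[
\eta=\frac{\delta}{2T\,h(P)\,(1+|c|)} .
\]
By Dirichlet's theorem, there is $(\xi,k)\in\Lambda^*$ with $|k|\leq1/\eta$ and $\Omega(1/\eta)\leq\xi\leq\eta$.
Let $\chi$ be this form multiplied by the integer $\lfloor1/(\xi h(P))\rfloor$.
Then $\chi\in\Lambda^*$ has moderate norm, and $|\chi(P)-1|\leq\eta\,h(P)$. Define
\[
\iota_B:\Lambda\to\Z^D,\qquad\iota_B(w)=\Theta^{-1}\big(\chi(w),\ w-\chi(w)c\big).
\]
Then $B\iota_B=\mathrm{id}$, and $\|B\|$ and $\|\iota_B\|$ are moderate.
Since $\Theta f=(1,\sum_af_ag_a)$, we have
\[
\Theta(\iota_B(P)-f)=\Big(\chi(P)-1,\ \Big(P-c-\sum_af_ag_a\Big)-(\chi(P)-1)c\Big).
\]
By~\eqref{eq:carrier} and the choice of $\eta$, the right-hand side has norm at most $\delta/T$. Hence
\begin{equation}
\label{eq:section}
|\iota_B(P)-f|\leq\delta .
\end{equation}

\smallskip\noindent\emph{Step 5: levels $n$ to $m'$.}
Put $\tau_j=\sigma^D$ for $n\leq j<m'$, and let $W'=BM^s$ and $\iota'=M^{-s}\iota_B$. Then $W'\iota'=\mathrm{id}$.
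By~\eqref{eq:section}, the vector $\iota'(P)$ differs from $\beta^{-s}f$ by at most $\frac12\beta^{-s}\min_af_a$.
As $P$ is a positive multiple of $\bu$, the pair $(W',\iota')$ is a balanced chart.
This proves (3), and (4) follows from the bounds above.

Finally, $B\iota_B(P)=P$ has no error, so~\eqref{eq:section} gives $|e(Bf)|\leq C\delta\eps_n$.
For $0\leq t\leq s$, it follows from~\eqref{eq:pisot} that
$|e(BM^t\bb_a)|\leq C(\beta^t\delta+1)\eps_n\leq C\rho$. This proves (2).
\end{proof}

\subsection{Iterating the construction}
\label{subsec:iterate}

Start from the chart $(W_0,\iota_0)$ at level $m_0=0$, and put $s_0=0$.
Suppose that we have a chart $(W_i,\iota_i)$ at level $m_i$.
Let $s_{i+1}$ be the least multiple of $D$ greater than $s_i$ such that
\begin{equation}
\label{eq:si}
\|W_i\|,\ \|\iota_i\|\leq\exp(s_{i+1}).
\end{equation}
Proposition~\ref{prop:stage}, applied with $s=s_{i+1}$, yields levels $n_{i+1}$ and $m_{i+1}$,
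and a balanced chart $(W_{i+1},\iota_{i+1})$ at level $m_{i+1}$.
This defines a ladder, which we fix from now on. We write $v_i=\iota_i(\bu)$.

\begin{lemm}
\label{lemm:estimates}
We have $n_{i+1}-n_i\leq s_i^{C_\alpha}$ for $i\geq1$, and $\sum_{j\geq n_i}\eps_j=o(\exp(-s_i))$ as $i\to\infty$.
\end{lemm}

\begin{proof}
By Proposition~\ref{prop:stage}~(4), we have $s_{i+1}\leq s_i^{C_\alpha}$ and $n_{i+1}-m_i\leq s_{i+1}^{C_\alpha}$.
Together with $m_i-n_i=s_i/D$, this gives the first claim.
Next, $\eps_j\leq C\exp(-2s_i)$ for $n_i\leq j<n_{i+1}$.
For $j\leq m_i$ this is Proposition~\ref{prop:stage}~(2), and for $j>m_i$ it follows from Proposition~\ref{prop:stage}~(1) and~\eqref{eq:chart}.
The second claim follows by summation, since the $s_i$ form an increasing sequence of integers.
\end{proof}

Let $X$ be the subshift of this ladder. Let $\varphi$ be given by Proposition~\ref{prop:ladder}~(2), and let $\pi=\varphi\bmod\Z^d$.
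For each $x\in X$ we fix a hierarchy satisfying~\eqref{eq:tail}.

\subsection{Coincidences}
\label{subsec:coincidences}

Fix a fibre of $\pi$ and a point $x$ in it.
If $y$ is in the fibre and a tile of $y$ starts at $t$, we call $(t,\varphi(S^ty))$ the \tdef{vertex} of this tile.
By~\eqref{eq:cocycle}, the vertices of two consecutive tiles of the same level differ by the vector of the first tile.
The vertices of all the points of the fibre lie in one coset of $\Lambda$, because their images under $\varphi$ agree modulo $\Z^d$.

\begin{lemm}
\label{lemm:overlap}
Let $i$ be large and let $y$ be in the fibre.
Let $V$ and $V'$ be the vertices of two tiles of level $m_i$, of $x$ and of $y$ respectively, which intersect.
Then $V'-V=W_iz$ for some $z\in\Z^D$ with $|z|\leq s_i^{C_\alpha}$.
The lower bound on $i$ and the constant do not depend on $x$ and $y$.
\end{lemm}

\begin{proof}
Let $\widetilde V$ and $\widetilde V'$ be the vertices of the tiles of level $n_{i+1}$ which contain the two given tiles.
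The difference $V-\widetilde V$ is a sum of vectors of letters of levels $m_i,\dots,n_{i+1}-1$, with at most $C$ letters from each level.
Let $z_1$ be the sum of their lifts, and define $z'_1$ in the same way from $V'-\widetilde V'$.
By Proposition~\ref{prop:stage}~(1), both are within distance $C(n_{i+1}-m_i)$ of $\R v_i$.

By~\eqref{eq:tail} and Lemma~\ref{lemm:estimates}, the error of $\widetilde V'-\widetilde V\in\Lambda$ is at most $\exp(-s_{i+1})$ when $i$ is large.
By~\eqref{eq:chart} and~\eqref{eq:si}, its image under $\iota_i$ is within distance $1$ of $\R v_i$. Put
\[
z=\iota_i(\widetilde V'-\widetilde V)+z'_1-z_1 .
\]
Then $W_iz=V'-V$, and $z=tv_i+z^\perp$ with $t\in\R$ and $|z^\perp|\leq R:=C(n_{i+1}-m_i)$.

Let $H$ be the largest height of level $m_i$. The two tiles intersect, so $|h(W_iz)|\leq H$.
As $h(W_iv_i)=1$, this gives $|t|\leq CRH$.
The same equality gives $H\min_a(v_i)_a\leq1$, so $H|v_i|\leq C$ because the chart is balanced.
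Hence $|z|\leq CR$, and we conclude by Lemma~\ref{lemm:estimates}.
\end{proof}

A tile of $x$ is \tdef{common} if every point of the fibre has a tile of the same level, with the same position and the same label.
The subtiles of a common tile are common.

\begin{lemm}
\label{lemm:common}
If $i$ is large, then in every tile of $x$ of level $m_i$, the common tiles of level $n_i-1$ cover a proportion at least $c_0$ of the positions.
\end{lemm}

\begin{proof}
Write $s=s_i$, and let $B:\Z^D\to\Lambda$ send $\bb_a$ to $w_{n_i}(a)$, so that $W_i=BM^s$.
Consider a tile of $x$ of level $m_i$, with vertex $V$ and label $a$. Its subtiles of level $n_i$ spell $\sigma^s(a)$. Let
\[
\mathcal Q=\{q\in\Z^D:\ \dist(q,\R f)\leq\kappa/2,\ \ 0\leq\ell(q)<\ell(M^s\bb_a)\}.
\]
By Lemma~\ref{lemm:inner}, each $q\in\mathcal Q$ is the abelianization of a proper prefix of $\sigma^s(a)$.
So $V+Bq$ is the vertex of one of these subtiles.
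The linear flow in direction $f$ on $\T^D$ returns to every neighbourhood of $0$ with bounded gaps, and $0\in\mathcal Q$.
Hence a proportion at least $c_0$ of the subtiles arises in this way.

We claim that, for $q\in\mathcal Q$, the point $V+Bq$ is the vertex of a tile of level $n_i$ of every $y$ in the fibre.
Consider the tile of $y$ of level $m_i$ which contains the position $h(V+Bq)$. Let $V'$ be its vertex and $b$ its label.
By Lemma~\ref{lemm:overlap}, $V'=V+BM^sz$ with $|z|\leq s^{C_\alpha}$.
By~\eqref{eq:pisot}, $\dist(M^sz,\R f)\leq C\vartheta^ss^{C_\alpha}\leq\kappa/2$ when $i$ is large.
So $q'=q-M^sz$ is within distance $\kappa$ of $\R f$. Moreover $V+Bq=V'+Bq'$, and
\[
0\leq h(Bq')<h(BM^s\bb_b).
\]
If $\ell(q')<0$, Lemma~\ref{lemm:inner} shows that $-q'$ is a non-zero vector with non-negative coordinates.
This would give $h(Bq')<0$. So $\ell(q')\geq0$, and $q'$ is the abelianization of a prefix of $\sigma^\infty(1)$.
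The upper bound on $h(Bq')$ shows that this prefix is shorter than $\sigma^s(b)$, which is itself a prefix of $\sigma^\infty(1)$.
This proves the claim.

All images under $\tau_{n_i-1}$ begin with the same letter.
Therefore a common tile of level $n_i-1$ starts at $h(V+Bq)$, for each $q\in\mathcal Q$.
The lemma follows from~\eqref{eq:comparable}.
\end{proof}

\begin{prop}
\label{prop:density}
For every fibre of $\pi$, the set of $t\geq0$ at which two points of the fibre have different letters has density zero.
\end{prop}

\begin{proof}
Let $\Delta_i$ be the union of the tiles of $x$ of level $n_i-1$ which are not common,
and let $\delta_i$ be the upper density of $\Delta_i$ in the non-negative integers.
Since $n_{i+1}-1\geq m_i$, a tile of $x$ of level $m_i$ is either disjoint from $\Delta_{i+1}$ or contained in it.
In the first case it is common, so it is disjoint from $\Delta_i$.
In the second case, when $i$ is large, at most a proportion $1-c_0$ of it lies in $\Delta_i$, by Lemma~\ref{lemm:common}.
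Hence $\delta_i\leq(1-c_0)\delta_{i+1}$ for all large $i$.
As all the $\delta_i$ are at most $1$, we get $\delta_i=0$ for large $i$.
Outside $\Delta_i$, all the points of the fibre agree with $x$.
\end{proof}

\section{Main results}
\label{sect:main}

\subsection{Translations which are factors of linearly recurrent subshifts}

\begin{theo}
\label{theo:factor}
Let $R_\alpha$ be a minimal translation of $\T^d$.
\begin{enumerate}
\item $R_\alpha$ is a topological factor of a linearly recurrent subshift if and only if $\B_1(\alpha)<\infty$.
\item $R_\alpha$ is a measurable factor of a linearly recurrent subshift if and only if $\B_2(\alpha)<\infty$.
\end{enumerate}
\end{theo}

\begin{proof}
Both conditions are sufficient by Propositions~\ref{prop:brjuno} and~\ref{prop:ladder}.

Conversely, let $R_\alpha$ be a factor of a linearly recurrent subshift. Put $p=1$ in the topological case and $p=2$ in the measurable case.
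The subshift is infinite, and we use the notation of Proposition~\ref{prop:BDM}.
Let $w_a(j)$ be a vector of $\Lambda$ of height $H_a(j)$ with the smallest possible error, and let $\eps_j=\max_a|e(w_a(j))|$.
Applying that proposition to $\alpha_1,\dots,\alpha_d$ gives $\sum_j\eps_j^p<\infty$.
There is also $L>1$ such that $H_a(j)\leq L^j$ for all $a$ and all large $j$.

For large $j$, the vectors $w_a(j+1)$ and $\sum_bM(j)_{ab}w_b(j)$ have the same height and small errors, so they are equal.
Suppose that a non-zero $\chi=(\xi,k)\in\Lambda^*$ vanishes on all the $w_a(j)$, for one large $j$.
Then it does so for all larger $j$. The heights tend to infinity and the errors tend to $0$, so $\xi=0$, which is impossible.
Since $\chi$ takes integer values on $\Lambda$, we obtain $j_0$ such that
\[
1\leq|\xi|L^j+d\,|k|\,\eps_j\qquad\text{for all $j\geq j_0$ and all non-zero }(\xi,k)\in\Lambda^* .
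\]
Choose $(\xi,k)$ with $|k|\leq2^m$ and $|\xi|=\Omega(2^m)$.
Then $\eps_j\geq2^{-m-1}/d$ whenever $j\geq j_0$ and $L^j\,\Omega(2^m)\leq1/2$. Hence
\[
\frac{\log(1/\Omega(2^m))}{\log L}\leq\#\{j:\eps_j\geq2^{-m-1}/d\}+O(1),
\]
uniformly in $m$. Multiply by $2^{-pm}$ and sum over $m$.
Each $j$ contributes at most $C\eps_j^p$ to the right-hand side, so $\B_p(\alpha)<\infty$.
\end{proof}

\subsection{Linearly recurrent natural codings}

\begin{theo}
\label{theo:coding}
Let $d\geq1$. There is a finite set $\mathcal S_d$ of substitutions with positive incidence matrices and with the following property.
For every quasi-Diophantine $\alpha\in\R^d$, the translation $R_\alpha$ has a linearly recurrent natural coding on $d+1$ letters,
generated by a product $\tau_0\tau_1\tau_2\cdots$ with $\tau_j\in\mathcal S_d$ for all $j\geq1$.
\end{theo}

\begin{proof}
Let $X$, $\varphi$ and $\pi$ be as in Section~\ref{subsec:iterate}.
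By Proposition~\ref{prop:ladder}, $X$ is linearly recurrent, $\varphi$ satisfies~\eqref{eq:cocycle} and $\pi$ is onto.
We check the three conditions of Definition~\ref{defi:natural}.

Let $E$ be the closed set of the points of $\T^d$ whose fibre contains two sequences with different letters at position $0$.
By Proposition~\ref{prop:density}, every forward orbit of $R_\alpha$ visits $E$ with frequency zero.
Integrating over the starting point shows that $E$ has measure zero.
Outside the null set $E^*=\bigcup_{t\in\Z}R_\alpha^tE$, the fibres are singletons. This is (1).

The sets $F_a+p$ cover $\R^d$ because $\pi$ is onto.
A point lying in two of them with different pairs $(a,p)$ projects to a point with two preimages, hence to $E^*$. This is (3).

Let $x\in X$ with $x_0=a$ and $\pi(x)\notin E^*$.
By compactness, the preimages of the points close to $\pi(x)$ are close to $x$.
They carry the letter $a$ at position $0$, and their images under $\varphi$ are close to $\varphi(x)$.
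So $\varphi(x)$ is an interior point of $F_a$.
Thus the boundary of $F_a$ projects into $E^*$, and it has measure zero.
The set $\pi^{-1}(\T^d\setminus E^*)$ is non-empty and invariant, hence dense in $X$.
So the interior of $F_a$ is dense in $F_a$. This is (2).
\end{proof}

A \tdef{bounded remainder set} is a measurable subset of $\T^d$ whose number of visits by almost every orbit in time $t$
differs from $t$ times its measure by a quantity bounded independently of $t$ and of the orbit.

\begin{coro}
\label{coro:brs}
In the codings of Theorem~\ref{theo:coding}, the image under $\pi$ of every cylinder is a bounded remainder set for $R_\alpha$.
\end{coro}

\begin{proof}
Let $U$ be a factor of $X$, and choose $i\geq1$ so that all the heights of level $m_i-1$ exceed $|U|$.
All tiles of level $m_i$ begin with the same tile of level $m_i-1$.
So the number of occurrences of $U$ which start in a tile of level $m_i$ depends only on its label.
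This defines a linear form $\lambda$ on $\R^D$.

Consider a run of consecutive tiles of level $n_{i+1}$, with total vector $w$.
By Proposition~\ref{prop:stage}~(1), the labels of its subtiles of level $m_i$ have abelianization $\iota_i(w)$.
The number of occurrences of $U$ starting in the run is therefore $\lambda(\iota_i(w))$.
The error of $w$ is bounded by $2\max|\varphi|$, so this number is $h(w)\lambda(v_i)+O(1)$.
Every interval differs from such a run by a bounded number of positions.
Since almost every fibre of $\pi$ is a singleton, the corollary follows.
\end{proof}

\subsection{Number-theoretical implications}

\begin{coro}
\label{coro:eigen}
Let $\theta$ be irrational, and let $q_n$ be the denominators of its convergents.
Then $\exp(2\pi i\theta)$ is a continuous eigenvalue of some linearly recurrent subshift if and only if
$\sum_n(\log q_{n+1})/q_n<\infty$.
It is a measurable eigenvalue of some linearly recurrent subshift if and only if $\sum_n(\log q_{n+1})/q_n^2<\infty$.
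\end{coro}

\begin{proof}
Apply Theorem~\ref{theo:factor} with $d=1$. For $q_n\leq Q<q_{n+1}$, the quantity $1/\Omega(Q)$ lies between $q_{n+1}$ and $2q_{n+1}$.
Comparison with an integral shows that $\B_p(\theta)$ is finite if and only if
$\sum_n(q_n^{-p}-q_{n+1}^{-p})\log q_{n+1}$ is. The series $\sum_nq_{n+1}^{-p}\log q_{n+1}$ always converges.
\end{proof}

The next statement extends the result of~\cite{BBJS} on cubic fields to all minimal algebraic translations,
with linearly recurrent codings in place of substitutive ones.

\begin{coro}
\label{coro:typical}
Let $d\geq1$. Almost every translation of $\T^d$ has a linearly recurrent natural coding,
and so does every minimal translation with algebraic coordinates.
On the other hand, for $\alpha$ in a residual subset of $\R^d$,
the translation $R_\alpha$ is not a measurable factor of any linearly recurrent subshift.
\end{coro}

\begin{proof}
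Almost every vector is Diophantine, by the Borel-Cantelli lemma.
An algebraic vector with $1,\alpha_1,\dots,\alpha_d$ rationally independent is Diophantine, by Liouville's inequality.
So Theorem~\ref{theo:coding} gives the first claim.
The function $\B_2:\R^d\to[0,\infty]$ is lower semicontinuous and infinite on $\Q^d$.
It is therefore infinite on a dense $G_\delta$ set, and Theorem~\ref{theo:factor} gives the second claim.
\end{proof}

\begin{rema}
\label{rema:gap}
A natural coding has $R_\alpha$ as a topological factor. By Theorem~\ref{theo:factor}, a linearly recurrent one
can therefore exist only under the Brjuno condition.
We have not decided whether it exists for every Brjuno vector which is not quasi-Diophantine.
Our construction also says nothing about the connectedness of the pieces $F_a$.
On the circle they cannot both be intervals unless $\alpha$ is badly approximable, since the coding would then be Sturmian.
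\end{rema}

\end{document}
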